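\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Weighted Hermite--Einstein metrics and dimension estimates]{Weighted Hermite--Einstein metrics and sharp dimension estimates for holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

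\begin{abstract}
We compare the holomorphic functions of polynomial growth on a complete K\"ahler manifold with the polynomials on \(\C^n\), when the manifold is a shrinking Ricci soliton or has non-negative Ricci curvature. We prove that Yau's sharp dimension inequality holds after integration in the order of growth, with no other curvature or volume hypothesis. This gives the optimal leading coefficient, and a bound at each integer order within a factor \(e\) of the Euclidean one in every dimension. For non-negative Ricci curvature we also show that \(n\) algebraically independent functions of polynomial growth force maximal volume growth, and deduce Yau's inequality itself at all integer orders whenever the volume growth is not maximal. The main tools are the weighted Hermite--Einstein structure on the tangent bundle of a soliton, applied to Wronskians, and a scale invariant estimate for Wronskians that needs only a sign on the Ricci curvature.
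\end{abstract}

\maketitle

\section{Introduction}

A guiding principle of K\"ahler geometry is that positive curvature makes holomorphic functions scarce. Let \(M\) be a connected complete K\"ahler manifold of complex dimension \(n\), and let \(r\) be the distance from a point. For real \(d\geq0\), write
\[
\O_d(M):=\{u\text{ holomorphic}: |u|\leq C(1+r)^d\text{ for some }C\},\qquad h_M(d):=\dim\O_d(M).
\]
Yau \cite{Yau93} asked whether non-negative bisectional curvature implies
\begin{equation}\label{eq:yau}
h_M(d)\leq h_{\C^n}(d)=\binom{n+\lfloor d\rfloor}{n}.
\end{equation}
This was proved by Ni \cite{Ni04} for maximal volume growth and by Chen--Fu--Yin--Zhu \cite{CFYZ06} in general. Liu \cite{Liu16a} extended it to non-negative holomorphic sectional curvature.

These proofs show that a non-zero element of \(\O_d(M)\) vanishes to order at most \(d\). That statement is false under Ricci curvature hypotheses, and the comparison with \(\C^n\) has remained open in two natural settings. The first is \(\Ric\geq0\). Here finite dimensionality is due to Colding--Minicozzi \cite{CM97}, and the best general bounds we know have the form \(C(n)d^n\) with a non-sharp constant; see \cite{Mok84,Ni04}. The second is that of \emph{shrinkers}, meaning complete K\"ahler manifolds with \(\Ric+\nabla^2f=g\). Here Munteanu--Wang \cite{MW14} proved finite dimensionality, and He--Ou \cite{HO24} obtained the sharp bound for \(d=1\), as well as power bounds under additional curvature assumptions. Shrinkers are quasi-projective by Sun--Zhang \cite{SZ24}, but we know of no earlier bound of order \(d^n\) that is uniform over all of them.

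Our starting point is the weighted Hermite--Einstein equation of Hallam--Lahdili \cite{HL24}. They show that the tangent bundle of a K\"ahler--Ricci soliton solves this equation with an exponential weight, and that solutions satisfy a weighted slope inequality for equivariant subsheaves. This theory has since been applied to Chern number inequalities \cite{HI26}. We apply it on non-compact manifolds, to the sheaves formed by the jets of holomorphic functions. It bounds the \emph{average} order of vanishing of a linear system at a general point, and that suffices for a sharp comparison.

\begin{thm}\label{thm:main}
Suppose that \(M\) is a shrinker, or that \(\Ric\geq0\). Then for every \(D>0\),
\[
\int_0^Dh_M(t)\,dt\leq\int_0^Dh_{\C^n}(t)\,dt.
\]
If \(M\) is a shrinker and equality holds for one \(D>1\), then \(M\) is flat \(\C^n\).
\end{thm}

The integration cannot be removed: in both classes, \eqref{eq:yau} fails at some non-integer \(d\) (Section \ref{sec:failure}). At integers, very little is lost.

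\begin{cor}\label{cor:main}
Suppose that \(M\) is a shrinker, or that \(\Ric\geq0\). Then:
\begin{enumerate}
\item \(h_M(d)<e\binom{n+d}{n}\) for every integer \(d\geq0\);
\item the limit of \(n!\,h_M(d)/d^n\) as \(d\to\infty\) exists and is at most \(1\);
\item inequality \eqref{eq:yau} holds for every integer \(d\) if \(M\) splits off a flat factor \(\C\), or if \(M\) does not carry \(n\) algebraically independent holomorphic functions of polynomial growth.
\end{enumerate}
\end{cor}

The last hypothesis can be read off from the volume. For non-negative bisectional curvature, the first assertion of the next theorem is part of a conjecture of Ni, proved by Liu \cite{Liu16b}.

\begin{thm}\label{thm:volume}
Suppose that \(\Ric\geq0\) and \(\Vol\,B(p,R)=o(R^{2n})\). Then \(M\) does not carry \(n\) algebraically independent holomorphic functions of polynomial growth. Consequently \eqref{eq:yau} holds for every integer \(d\).
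\end{thm}

We do not decide \eqref{eq:yau} at integer orders in the remaining case, where there are \(n\) independent functions and no flat factor. There our bounds are Theorem \ref{thm:main} and parts (1) and (2) of Corollary \ref{cor:main}.

For shrinkers, Theorem \ref{thm:main} is the rank one case of a result on bundles. Let \(\ell_1(n,q)\leq\ell_2(n,q)\leq\cdots\) be the sequence in which each integer \(k\geq0\) occurs \(q\binom{n+k-1}{k}\) times. It lists the degrees in a homogeneous basis of the \(\C^q\)-valued polynomials on \(\C^n\). We abbreviate \(\ell_i(n):=\ell_i(n,1)\).

\begin{thm}\label{thm:bundle}
Let \(E\) be an equivariant Hermitian holomorphic bundle of rank \(q\) on a shrinker, whose weighted mean curvature is at most \(c\,\Id_E\). Let \(s_1,\ldots,s_N\) be linearly independent holomorphic sections in \(L^2(e^{-f})\), with \(\Lie_{\nabla f}s_i=\lambda_is_i\) and \(\lambda_i\in\R\). Then
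\[
\sum_{i=1}^N(\lambda_i+c)\geq\sum_{i=1}^N\ell_i(n,q).
\]
\end{thm}

This covers holomorphic forms and pluri-anticanonical sections, and is sharp for both on \(\C^n\).

Playing jets against the positivity of the tangent bundle is an established idea for compact Fano manifolds; see Ran--Clemens \cite{RC00}. The closest precedent is the proof by Lyu--Zhang \cite{LZ26} that \(h^0(-mK_X)\leq h^0(-mK_{\mathbb{P}^n})\) when \(T_X\) is slope semistable, which uses the same filtration by jets.\footnote{We quote \cite{LZ26} from memory, and use no result from it.} What is new here is the weighted and non-compact setting. In it, a Wronskian involves derivatives of high order, which cannot be estimated one at a time without bounds on the full curvature tensor. We control Wronskians through the second fundamental forms of the jet filtration, as in Ahlfors' theory of associated curves \cite{Ahl41}.

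\subsection*{Outline}
Section \ref{sec:wHE} recalls the weighted Hermite--Einstein equation on a shrinker, and Section \ref{sec:examples} gives examples.

In Section \ref{sec:wronskians} we construct Wronskians and derive the differential inequality that they satisfy.

In Section \ref{sec:slope} we prove Theorem \ref{thm:bundle} and specialise it to functions.

In Section \ref{sec:ricci} we treat non-negative Ricci curvature.

In Section \ref{sec:dimension} we deduce the remaining results stated above.

\section{The weighted Hermite--Einstein equation on a shrinker}\label{sec:wHE}

In this section we fix conventions and justify the one integration by parts that we need.

\subsection{Background}
Write \(T:=T^{1,0}M\) and \(\Box:=\frac12\Delta\). The mean curvature \(K\) of a Hermitian holomorphic bundle is normalised so that \(K_T=\Ric\). A holomorphic section \(s\) then satisfies
\begin{equation}\label{eq:bochner}
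\Box|s|^2=|\nabla s|^2-\langle Ks,s\rangle,\qquad \Box\log|s|^2\geq-\frac{\langle Ks,s\rangle}{|s|^2}\quad\text{where }s\neq0.
\end{equation}
We will also use that, for a smooth \(\sigma>0\) and \(\epsilon>0\),
\begin{equation}\label{eq:reg}
\Box\log(\epsilon+\sigma)\geq\frac{\sigma}{\epsilon+\sigma}\,\Box\log\sigma,
\end{equation}
which follows from the convexity of \(t\mapsto\log(\epsilon+e^t)\).

Now let \((M,g,f)\) be a shrinker. The field \(X:=\nabla f\) is real holomorphic, and \(JX\) is Killing. Put \(\Delta_f:=\Delta-X\) and \(\Box_f:=\frac12\Delta_f\). Inequality \eqref{eq:reg} holds for \(\Box_f\) as well. After adding a constant to \(f\),
\begin{equation}\label{eq:soliton}
\Scal+|\nabla f|^2=2f,\qquad\Delta_ff=2n-2f.
\end{equation}
We use three known facts.
\begin{itemize}
\item \(\Scal\geq0\) \cite{Che09}.
\item \(\frac12(r-C)_+^2\leq f\leq\frac12(r+C)^2\), and volume grows at most polynomially \cite{CZ10}.
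\item \(\Delta_f\) has discrete spectrum on \(L^2(e^{-f})\) \cite{HN14}.
\end{itemize}
In particular \(X\) is complete; we denote its flow by \(\varphi_t\). Let \(\nu\) be the probability measure proportional to \(e^{-f}dV\).

\begin{lemma}\label{lem:parts}
Let \(u\in L^1(\nu)\) be smooth. Suppose that \(\Box_fu\geq a-b\) almost everywhere, where \(a\geq0\) and \(b\) is bounded. Then \(\int a\,d\nu\leq\int b\,d\nu\).
\end{lemma}

\begin{proof}
Let \(\chi_R:=\chi(f/R)\), where \(0\leq\chi\leq1\) equals \(1\) on \([0,1]\) and \(0\) on \([2,\infty)\). By \eqref{eq:soliton}, \(\Box_f\chi_R\) is bounded independently of \(R\geq1\), and it is supported in \(\{f\geq R\}\). Thus \(\int\chi_R\Box_fu\,d\nu=\int u\,\Box_f\chi_R\,d\nu\to0\). Now apply Fatou's lemma.
\end{proof}

\subsection{The weighted mean curvature}
A Hermitian holomorphic bundle \(E\) is \emph{equivariant} if the \(\C\)-action generated by \(X\) and \(JX\) is lifted holomorphically to \(E\), with \(JX\) preserving the metric. Put \(\Lie_Xs:=\frac{d}{dt}|_{t=0}\varphi_t^*s\). Then \(\Phi:=\nabla_X-\Lie_X\) is a Hermitian endomorphism of \(E\).

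\begin{defn}
The \emph{weighted mean curvature} of \(E\) is \(K_f:=K+\Phi\). The bundle is \emph{weighted Hermite--Einstein} if \(K_f=c\,\Id_E\) for a constant \(c\).
\end{defn}

Up to normalisation, \(\Phi\) is the bundle moment map of \cite{HL24}, and this is their equation with both weights equal to \(e^{-f}\). Like \(K\), the endomorphism \(K_f\) acts as a derivation on tensor products. By \eqref{eq:bochner}, a holomorphic section with \(\Lie_Xs=\lambda s\), \(\lambda\in\R\), satisfies
\begin{equation}\label{eq:wbochner}
\Box_f|s|^2=|\nabla s|^2-\langle K_fs,s\rangle-\lambda|s|^2.
\end{equation}
We call \(\lambda\) the \emph{weight} of \(s\).

\section{Examples}\label{sec:examples}

In this section we list the bundles to which Theorem \ref{thm:bundle} is most naturally applied, and show that Theorem \ref{thm:main} has no pointwise version.

\subsection{Tensor bundles}\label{sec:tensors}
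On \(T\) we have \(\Phi=\nabla X=\nabla^2f\), so
\[
K_f=\Ric+\nabla^2f=\Id_T,
\]
as observed in \cite[Section 3.3]{HL24}. Hence every parallel subbundle of \((T^*)^{\otimes k}\) is weighted Hermite--Einstein with \(c=-k\), and \(K_M^{-m}\) is weighted Hermite--Einstein with \(c=mn\). On flat \(\C^n\), with \(f=\frac12|z|^2\), a section of one of these bundles with homogeneous coefficients of degree \(\ell\) has weight \(\ell-c\). So Theorem \ref{thm:bundle} is sharp for every \(N\).

On a K\"ahler--Einstein Fano manifold all weights vanish. The mean of the first \(\binom{n+k}{n}\) numbers \(\ell_i(n)\) is \(nk/(n+1)\), so the theorem gives \(h^0(K_M^{-m})\leq\binom{n+m(n+1)}{n}\). This is the inequality of \cite{LZ26} in that case.

\subsection{Non-integer orders}\label{sec:failure}
Stenzel's Ricci-flat metric \cite{Ste93} on \(\{\sum z_i^2=1\}\subset\C^4\) has \(|z|\) comparable to \(r^{3/2}\) at infinity. Thus \(h_M(3/2)\geq5>4=h_{\C^3}(3/2)\). The equation of a tangent hyperplane lies in \(\O_{3/2}(M)\) and vanishes to order \(2\).

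For a shrinker, take the Calabi ansatz soliton on the total space of \(\O(-1,-1)\to\mathbb{P}^1\times\mathbb{P}^1\) \cite{DW11}. It is
\[
g=\frac{dx^2}{\Theta}+\Theta\,\theta^2+(2+x)g_B,\qquad f=\gamma x+\mathrm{const},\qquad x\geq-1.
\]
Here \(\theta\) is the connection form, \(\Ric(g_B)=2g_B\), \(\Theta(-1)=0\), and
\[
\big((2+x)^2e^{-\gamma x}\Theta\big)'=-2x(2+x)^2e^{-\gamma x}.
\]
The right-hand side must have integral zero over \([-1,\infty)\). This says \(\gamma^3+\gamma^2-2\gamma-6=0\), so \(1<\gamma<2\). Since \(\Theta\sim2x/\gamma\), the four functions that are linear on the fibres grow like \(x^{\gamma/2}\), that is, like \(r^\gamma\). Again \(h_M(\gamma)\geq5>4\).

\section{Wronskians}\label{sec:wronskians}

In this section \(M\) is any connected K\"ahler manifold, \(E\) is a Hermitian holomorphic bundle of rank \(q\), and \(V\subset H^0(M,E)\) has finite dimension \(N\geq1\).

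\subsection{The jet filtration}
Let \(V_k(x)\subset V\) consist of the sections vanishing to order at least \(k\) at \(x\). The dimension of \(V_k(x)\) takes its minimum away from a proper analytic subset, and this minimum is zero for large \(k\). Let \(k_0\) be the last index for which it is non-zero. On the complement \(M^\circ\) of a proper analytic subset we obtain holomorphic subbundles
\[
M^\circ\times V=V_0\supset V_1\supset\cdots\supset V_{k_0+1}=0.
\]
Taking \(k\)th derivatives defines holomorphic maps
\[
\sigma_k:V_k\to\Sym^kT^*\otimes E\subset(T^*)^{\otimes k}\otimes E
\]
with kernel \(V_{k+1}\). Put
\[
r_k:=\mathrm{rk}(V_k/V_{k+1}),\qquad N_j:=\sum_{k<j}r_k,\qquad\kappa=\kappa(V):=\sum_kk\,r_k.
\]
Thus \(\kappa/N\) is the average order of vanishing of \(V\) at a general point.

\begin{lemma}\label{lem:count}
We have \(\kappa\geq\sum_{i\leq N}\ell_i(n,q)\). If \(V\) consists of functions whose differentials span a space of dimension at most \(n'\) at every point, then \(\kappa\geq\sum_{i\leq N}\ell_i(n')\). If \(V\) consists of functions, \(N\geq n+1\) and \(\kappa=\sum_{i\leq N}\ell_i(n)\), then \(r_1=n\).
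\end{lemma}

\begin{proof}
We have \(r_k\leq q\binom{n+k-1}{k}\). List each \(k\) with multiplicity \(r_k\), in increasing order. The \(i\)th term is then at least \(\ell_i(n,q)\), which gives the first and last claims. For the second, near a general point \(V\) is pulled back by a submersion to a manifold of dimension at most \(n'\).
\end{proof}

For \(1\leq j\leq k_0+1\), let
\[
\mathcal{T}_j:=\bigotimes_{k<j}\Lambda^{r_k}(\Sym^kT^*\otimes E).
\]
At \(x\in M^\circ\), choose a basis \((s_a)\) of \(V\) such that the \(s_a\) with \(a>N_k\) span \(V_k(x)\) for each \(k\). Let \((s_a^*)\) be the dual basis, and define
\[
W_j(x):=(s_1^*\wedge\cdots\wedge s_{N_j}^*)\otimes\bigotimes_{k<j}\ \bigwedge_{N_k<a\leq N_{k+1}}\sigma_k(s_a)\ \in\ \Lambda^{N_j}V^*\otimes\mathcal{T}_{j,x}.
\]
This is non-zero. It does not depend on the basis, since two such bases differ by a block triangular matrix. We call \(W:=W_{k_0+1}\) the \emph{Wronskian} of \(V\).

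\begin{lemma}\label{lem:extend}
Each \(W_j\) extends holomorphically to \(M\).
\end{lemma}

\begin{proof}
In local coordinates and a local frame, the \((j-1)\)-jet is a holomorphic map from \(V\) to \(\bigoplus_{k<j}\Sym^kT^*\otimes E\). Take its \(N_j\)th exterior power and project to the summand \(\mathcal{T}_j\). At \(x\in M^\circ\), an element of \(V_k(x)\) has no components of degree below \(k\). So the result there is \(W_j(x)\).
\end{proof}

\subsection{A differential inequality}
Fix an inner product on \(V\). For a local holomorphic section \(s\) of \(V_k\), viewed as a \(V\)-valued function, and for \(v\in T\), let \(A_k(v)s\) be the component of \(\partial_vs\) orthogonal to \(V_k\). This is the second fundamental form of \(V_k\), and \(A_{k_0+1}=0\). We use the Hilbert--Schmidt norm \(|A_k|\) and the operator norm \(\|\sigma_k\|\), and set \(|W_0|:=1\).

\begin{prop}\label{prop:toda}
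On \(M^\circ\):
\begin{enumerate}
\item \(|W_{j+1}|\leq|W_j|\,\|\sigma_j\|^{r_j}\) for \(0\leq j\leq k_0\);
\item \(\|\sigma_k\|\leq|A_k|\,\|\sigma_{k-1}\|\) for \(1\leq k\leq k_0\);
\item \(\Box\log|W_j|^2\geq|A_j|^2-\langle KW_j,W_j\rangle/|W_j|^2\) for \(1\leq j\leq k_0+1\), where \(K\) is the mean curvature of \(\mathcal{T}_j\).
\end{enumerate}
\end{prop}

\begin{proof}
For (1), compute \(W_j\) in an orthonormal basis.

For (2), let \(s(x;\cdot)\in V_k(x)\) depend holomorphically on \(x\). In a local trivialisation, \(\partial_y^\alpha s(x;y)|_{y=x}=0\) for \(|\alpha|<k\). Differentiating these identities in the direction \(v\) shows that \(\partial_vs\in V_{k-1}(x)\) and
\[
\sigma_{k-1}(\partial_vs)=-\iota_v\sigma_k(s).
\]
Since \(\sigma_{k-1}\) kills \(V_k\), we may replace \(\partial_vs\) by \(A_k(v)s\). Now sum the squared norms over a unitary basis of \(T\).

For (3), write locally \(W_j=w\otimes\tau\). Here \(w\) is a holomorphic frame for the determinant of the annihilator of \(V_j\) in \(V^*\), and \(\tau\) is a holomorphic section of \(\mathcal{T}_j\). The curvature formula for a subbundle of a flat bundle gives \(\Box\log|w|^2=|A_j|^2\). Apply \eqref{eq:bochner} to \(\tau\).
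\end{proof}

By (2), \(r_k\geq1\) for all \(k\leq k_0\). Hence \(k_0<N\) and \(\kappa\leq N^2\).

\section{The weighted slope inequality}\label{sec:slope}

In this section \(M\) is a shrinker.

\subsection{Sections of bundles}
Theorem \ref{thm:bundle} follows from Lemma \ref{lem:count} and the next result. It expresses that \(V_k/V_{k+1}\), as a subsheaf of \(\Sym^kT^*\otimes E\), has weighted slope at most \(c-k\).

\begin{prop}\label{prop:slope}
In the setting of Theorem \ref{thm:bundle}, let \(V\) be the span of the \(s_i\). Then \(\log^+|W|\in L^1(\nu)\) and \(\kappa(V)\leq\sum_i(\lambda_i+c)\).
\end{prop}

\begin{proof}
Declare the \(s_i\) orthonormal. For \(I\subset\{1,\ldots,N\}\) of size \(N_j\), let \(W_{j,I}\in H^0(M,\mathcal{T}_j)\) be the value of \(W_j\) on \(\bigwedge_{i\in I}s_i\). The construction of \(W_j\) commutes with \(\varphi_t^*\), so \(W_{j,I}\) has weight \(\lambda_I:=\sum_{i\in I}\lambda_i\). Therefore
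\[
\tfrac12X|W_j|^2=\langle\Phi W_j,W_j\rangle+\sum_I\lambda_I|W_{j,I}|^2.
\]
By Section \ref{sec:tensors}, the weighted mean curvature of \(\mathcal{T}_j\) is at most \(\sum_{k<j}r_k(c-k)\). Proposition \ref{prop:toda}(3) now gives
\[
\Box_f\log|W_j|^2\geq|A_j|^2-b_j,\qquad b_j:=\max_I\lambda_I+\sum_{k<j}r_k(c-k).
\]

Suppose that \(\log^+|W_j|\in L^1(\nu)\). Then \(\log(\epsilon+|W_j|^2)\) is smooth and integrable. By \eqref{eq:reg} and Lemma \ref{lem:parts},
\[
\int\frac{|W_j|^2}{\epsilon+|W_j|^2}\big(|A_j|^2-b_j\big)\,d\nu\leq0.
\]
Letting \(\epsilon\to0\), we obtain
\begin{equation}\label{eq:chernweil}
\int|A_j|^2\,d\nu\leq b_j.
\end{equation}

The integrability hypothesis holds by induction on \(j\). Indeed, Proposition \ref{prop:toda}(1) and (2) give
\[
\log^+|W_j|\leq N\log^+\|\sigma_0\|+\kappa\sum_{1\leq i<j}\log^+|A_i|.
\]
Here \(\|\sigma_0\|^2\leq\sum|s_i|^2\) is integrable, and so is \(|A_i|^2\) for \(i<j\), by \eqref{eq:chernweil}.

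Finally take \(j=k_0+1\) in \eqref{eq:chernweil}. This gives \(0\leq\sum\lambda_i+Nc-\kappa\).
\end{proof}

\subsection{Functions of polynomial growth}
The link between growth and the spectrum of \(\Delta_f\) appears in \cite{HO24}. We prove the form that we need.

\begin{lemma}\label{lem:eigen}
The space \(\O_d(M)\) lies in \(L^2(\nu)\). It is spanned by functions of weight at most \(d\), and these weights are eigenvalues of \(-\Delta_f\).
\end{lemma}

\begin{proof}
Let \(u\in\O_d(M)\) and \(u_t:=u\circ\varphi_t\), for \(t\geq0\). Since \(X(f)\leq2f\), we have \(|u_t|\leq Ce^{dt}(1+f)^{d/2}\). So \(u_t\in\O_d(M)\) and \(\|u_t\|_{L^2(\nu)}\leq Ce^{dt}\).

The function \(u_t\) is harmonic. Caccioppoli's inequality therefore bounds \(\int_{B(p,\rho)}|\nabla u_t|^2\) by a power of \(\rho\), locally uniformly in \(t\). Hence
\[
\partial_tu_t=Xu_t=-\Delta_fu_t
\]
is bounded in \(L^2(\nu)\), locally uniformly in \(t\). As \(M\) is complete, \(\Delta_f\) is essentially self-adjoint. It follows that \(\langle u_t,\phi\rangle=e^{\lambda t}\langle u,\phi\rangle\) whenever \(\phi\in L^2(\nu)\) and \(-\Delta_f\phi=\lambda\phi\). By the growth bound this vanishes for \(\lambda>d\).

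Thus \(u_t=\sum_{\lambda\leq d}e^{\lambda t}u^{(\lambda)}\) is a finite sum of eigenfunctions. Each \(u^{(\lambda)}\) is a linear combination of finitely many \(u_t\), so it lies in \(\O_d(M)\). It then has weight \(\lambda\).
\end{proof}

\subsection{The case of equality}

\begin{prop}\label{prop:rigid}
Let \(u_1,\ldots,u_N\in L^2(\nu)\) be linearly independent holomorphic functions of weights \(\lambda_i\). If \(N\geq n+1\) and \(\sum\lambda_i=\sum_{i\leq N}\ell_i(n)\), then \(M\) is flat \(\C^n\).
\end{prop}

\begin{proof}
Proposition \ref{prop:slope} and Lemma \ref{lem:count} give \(\kappa=\sum\lambda_i\) and \(r_1=n\). So \(W\) has weight \(\kappa\), and is a section of a bundle with \(K_f=-\kappa\,\Id\). By \eqref{eq:wbochner}, \(\Box_f|W|^2=|\nabla W|^2\), whence
\[
\Box_f\log(1+|W|^2)\geq\frac{|\nabla W|^2}{(1+|W|^2)^2}.
\]
Lemma \ref{lem:parts} shows that \(W\) is parallel. Then \(\langle KW,W\rangle=0\) by \eqref{eq:bochner}.

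A Hermitian endomorphism \(H\) of \(T\) acts on covariant tensors as a derivation \(H^\#\). Define a Hermitian endomorphism \(P\) by
\[
\tr(PH)=-\langle H^\#W,W\rangle.
\]
It is parallel, and \(\tr(P\,\Ric)=0\). Because \(r_1=n\), the bundle containing \(W\) is \(\Lambda^nT^*\) tensored with a bundle of covariant tensors. Therefore \(P\geq|W|^2\,\Id>0\).

The universal cover of \(M\) splits along the eigenspaces of \(P\). Since \(\nabla^2f=g-\Ric\) respects the splitting, each factor is a shrinker, and so has non-negative scalar curvature. Now \(\tr(P\,\Ric)=0\) forces \(\Scal=0\). The identity \(\Delta_f\Scal=2\,\Scal-2|\Ric|^2\) gives \(\Ric=0\). Thus \(\nabla^2f=g\), and \(M\) is Euclidean.
\end{proof}

\section{Non-negative Ricci curvature}\label{sec:ricci}

In this section \(M\) is complete with \(\Ric\geq0\), and \(V\) consists of functions. The bundles \(\mathcal{T}_j\) have \(K\leq0\), so Proposition \ref{prop:toda}(3) reads
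\begin{equation}\label{eq:subharmonic}
\Box\log|W_j|^2\geq|A_j|^2.
\end{equation}
In place of the weight \(e^{-f}\) we use the mean value inequality of Li--Schoen \cite{LS84}: a non-negative subharmonic function \(w\) on \(B(x,2\rho)\) satisfies
\begin{equation}\label{eq:mvi}
\sup_{B(x,\rho)}w\leq\frac{C(n)}{\Vol\,B(x,2\rho)}\int_{B(x,2\rho)}w.
\end{equation}

\subsection{An estimate for the Wronskian}
For \(V\) spanned by \(1\) and \(u\), the next result is the usual gradient estimate.

\begin{thm}\label{thm:local}
Suppose that an orthonormal basis of \(V\) satisfies \(\sum|u_i|^2\leq1\) on \(B(p,R)\). Then \(|W|(p)\leq C(n,N)R^{-\kappa}\).
\end{thm}

\begin{proof}
As \(W\) is a covariant tensor of degree \(\kappa\), we may rescale so that \(R=1\). We may also assume \(\kappa\geq1\). Put \(\delta:=1/\kappa\) and \(B_j:=B(p,4^{-j})\). We show by induction that \(|W_j|\leq C\) on \(B_j\), with constants depending only on \(n\) and \(N\). The case \(j=1\) holds because \(|W_1|=\|\sigma_0\|\leq1\).

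Assume the claim for all \(i\leq j\), where \(j\leq k_0\). For such \(i\), the smooth function \(v:=(\epsilon+|W_i|^2)^{\delta/2}\) satisfies
\[
\Box v\geq\frac{\delta}{2}\,v\,\frac{|W_i|^2}{\epsilon+|W_i|^2}\,|A_i|^2
\]
on \(M^\circ\), by \eqref{eq:reg} and \eqref{eq:subharmonic}. For any Lipschitz cut-off \(\chi\) we have \(\int\chi^2v\Delta v\leq\int|\nabla\chi|^2v^2\). Choose \(\chi\) supported in \(B_j\) and equal to \(1\) on \(\frac12B_j\), and let \(\epsilon\to0\). With volume doubling, this gives
\begin{equation}\label{eq:Q}
\int_{\frac12B_j}Q\leq C\,\Vol(\tfrac12B_j),\qquad Q:=1+\sum_{i=1}^j|W_i|^{2\delta}|A_i|^2.
\end{equation}

Fix a point of \(B_j\cap M^\circ\). Let \(w=|W_{i_0}|\) be the smallest of \(|W_1|,\ldots,|W_j|\) there, so that \(0<w\leq1\). Then \(|A_i|^2\leq Qw^{-2\delta}\) for all \(i\leq j\), and \(Qw^{-2\delta}\geq1\). Proposition \ref{prop:toda}(2) gives \(\|\sigma_k\|\leq(Qw^{-2\delta})^{k/2}\) for \(k\leq j\). By Proposition \ref{prop:toda}(1),
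\[
|W_{j+1}|\leq w\prod_{k=i_0}^j\|\sigma_k\|^{r_k}\leq w\,(Qw^{-2\delta})^{\kappa/2}=Q^{\kappa/2}.
\]
That is, \(|W_{j+1}|^{2\delta}\leq Q\). The function \((\epsilon+|W_{j+1}|^2)^\delta\) is subharmonic, so \eqref{eq:mvi} and \eqref{eq:Q} bound \(|W_{j+1}|\) on \(B_{j+1}\).
\end{proof}

\begin{cor}\label{cor:ricci}
If \(V\) has a basis \(u_i\in\O_{d_i}(M)\), then \(\kappa(V)\leq\sum d_i\).
\end{cor}

\begin{proof}
Fix \(p\in M^\circ\). For \(R\geq1\) and a suitable constant \(C'\), Theorem \ref{thm:local} applies to the basis \(u_i/(C'R^{d_i})\). Hence
\[
0<|W(u_1\wedge\cdots\wedge u_N)|(p)\leq CR^{\sum d_i-\kappa}.
\]
Let \(R\to\infty\).
\end{proof}

\begin{rem}
The same inequality holds for homogeneous holomorphic functions, of degrees \(d_i\), on the cone over a compact Sasaki manifold, provided \(n\geq2\) and the cone has \(\Ric\geq0\). Indeed \(|W|=r^{\sum d_i-\kappa}\phi\) for a function \(\phi\) on the link. At a maximum of \(\phi\), \eqref{eq:bochner} gives
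\[
0\leq r^2\Delta\log|W|\leq(2n-2)\Big(\sum d_i-\kappa\Big).
\]
This is a sequence of obstructions to Sasaki--Einstein metrics, one for each \(N\). The case \(N=2\) and the limit \(N\to\infty\) are the Lichnerowicz and Bishop obstructions of \cite{GMSY07}.
\end{rem}

\subsection{Volume growth}
Corollary \ref{cor:ricci} and Lemma \ref{lem:count} show that \(h_M(d)\) is finite. The next proof combines a Bergman kernel bound with a determinant argument of the kind used by Li \cite{Li97}.

\begin{prop}\label{prop:collapse}
If \(\Vol\,B(p,R)=o(R^{2n})\), then \(h_M(d)=o(d^n)\).
\end{prop}

\begin{proof}
Define
\[
F(\epsilon,R):=\epsilon^{2n}\int_{B(p,R)}\frac{dV(x)}{\Vol\,B(x,\epsilon R)},\qquad F(\epsilon):=\limsup_{R\to\infty}F(\epsilon,R).
\]
Fix \(d\), and put \(N:=h_M(d)\) and \(m:=4(d+n+1)\). We first prove that
\begin{equation}\label{eq:packing}
N\leq C(n)\,m^nF(m^{-1/2}).
\end{equation}

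Let \(\psi_R:=m\log(1+r^2/R^2)\). Let \(G(R)\) be the Gram determinant of a fixed basis of \(\O_d(M)\) in \(L^2(e^{-\psi_R})\). By the inequalities of Hadamard and Bishop, \(G(R)\leq CR^{N(2d+2n)}\) for \(R\geq1\). So there are arbitrarily large \(R\) with \(R\,\partial_R\log G\leq Nm/2\).

For such an \(R\), put \(\beta:=\sum|u_a|^2e^{-\psi_R}\), where \((u_a)\) is an orthonormal basis. Then \(\int\beta=N\), and
\[
R\,\partial_R\log G=\int\frac{2mr^2}{R^2+r^2}\,\beta\geq m\int_{\{r\geq R\}}\beta.
\]
Therefore \(\int_{B(p,R)}\beta\geq N/2\).

Laplacian comparison gives \(\Delta\psi_R\leq\mu:=4nm/R^2\) in the weak sense. For \(u\) holomorphic, \(w:=|u|^2e^{-\psi_R}\) thus satisfies \(\Delta w\geq-\mu w\). Apply \eqref{eq:mvi} to the subharmonic function \(e^{\sqrt\mu\,t}w\) on \(M\times\R\), on a ball of radius \(R/\sqrt m\). We get
\[
w(x)\leq\frac{C(n)}{\Vol\,B(x,R/\sqrt m)}\int_Mw.
\]
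Maximising over \(u\) of unit norm gives \(\beta(x)\leq C(n)/\Vol\,B(x,R/\sqrt m)\). This proves \eqref{eq:packing}.

It remains to show that \(F(\epsilon)\to0\) as \(\epsilon\to0\). Otherwise there are \(\eta>0\), \(\epsilon_i\to0\) and \(R_i\to\infty\) with \(F(\epsilon_i,R_i)\geq\eta\). By Bishop--Gromov, \(F(\epsilon,R)\) is non-decreasing in \(\epsilon\). So for each fixed \(\epsilon\) we have \(F(\epsilon,R_i)\geq\eta\) when \(i\) is large.

A subsequence of \((M,R_i^{-2}g,p)\), with volume normalised on the unit ball, converges to a metric measure space \((Y,\mathfrak m,y_0)\). In the limit,
\[
\int_{\bar B(y_0,1)}\frac{\epsilon^{2n}}{\mathfrak m(B(y,\epsilon))}\,d\mathfrak m(y)\geq\eta\qquad\text{for all }0<\epsilon\leq1.
\]
The integrand is bounded and decreases as \(\epsilon\downarrow0\). Hence there is a set of positive measure on which \(\mathfrak m(B(y,\epsilon))\leq C\epsilon^{2n}\) for all \(\epsilon\leq1\). This set has positive \(2n\)-dimensional Hausdorff measure. But the sequence is collapsed, so \(Y\) has Hausdorff dimension at most \(2n-1\), by Cheeger--Colding \cite[Theorem 3.1]{CC97}. This is a contradiction.
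\end{proof}

\section{The dimension estimates}\label{sec:dimension}

In this section \(M\) is a shrinker or has \(\Ric\geq0\). Let \(n'\leq n\) be the largest number of holomorphic functions of polynomial growth whose differentials are independent at some point. Such functions are algebraically independent. We assume \(n'\geq1\), since otherwise \(h_M\equiv1\) and there is nothing to prove. Put
\[
\lambda_i(M):=\inf\{d\geq0:h_M(d)\geq i\}\in[0,\infty].
\]

\begin{prop}\label{prop:major}
For all \(N\) and all \(D>0\),
\[
\sum_{i\leq N}\lambda_i(M)\geq\sum_{i\leq N}\ell_i(n'),\qquad\int_0^Dh_M\leq\int_0^Dh_{\C^{n'}}.
\]
\end{prop}

\begin{proof}
We may assume \(\lambda_N(M)<\infty\). Given \(d_i>\lambda_i(M)\), choose linearly independent \(u_i\in\O_{d_i}(M)\), with span \(V\). On a shrinker, Lemma \ref{lem:eigen} lets us take \(u_i\) of weight at most \(d_i\). By Proposition \ref{prop:slope} or Corollary \ref{cor:ricci}, \(\kappa(V)\leq\sum d_i\). Lemma \ref{lem:count} now gives the first inequality.

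The second follows from the first, because
\begin{equation}\label{eq:riesz}
\int_0^Dh_M=\sum_i(D-\lambda_i(M))_+=\sup_N\sum_{i\leq N}(D-\lambda_i(M)),
\end{equation}
and \(\lambda_i(\C^{n'})=\ell_i(n')\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality follows from Proposition \ref{prop:major}, since \(n'\leq n\).

Suppose that \(M\) is a shrinker and equality holds at some \(D>1\). Let \(N\) attain the supremum in \eqref{eq:riesz}. Then \(\sum_{i\leq N}\lambda_i(M)=\sum_{i\leq N}\ell_i(n)\), and \(N\) attains the corresponding supremum for \(\C^n\). The latter forces \(N\geq n+1\). Since the spectrum is discrete, Lemma \ref{lem:eigen} provides independent functions of weights at most \(\lambda_i(M)\), for \(i\leq N\). By Theorem \ref{thm:bundle} these weights have sum exactly \(\sum_{i\leq N}\ell_i(n)\). Proposition \ref{prop:rigid} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
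(1) Write \(a_j:=\binom{n+j}{n}\). The ratio \(a_{j+1}/a_j=1+n/(j+1)\) decreases with \(j\). So if \(t:=(d+1)/n\) and \(\rho:=1+1/t\), then \(a_j\leq a_d\,\rho^{j-d}\) for all \(j\geq0\). For an integer \(k\geq1\), Theorem \ref{thm:main} gives
\[
k\,h_M(d)\leq\int_0^{d+k}h_M\leq\sum_{j=0}^{d+k-1}a_j<a_d\,\frac{\rho^k}{\rho-1}=a_d\,t\,(1+1/t)^k.
\]
Take \(k=\lceil t\rceil\). The function \(t(1+1/t)^k\) increases on \((k-1,k]\). Hence \(h_M(d)<a_d(1+1/k)^k<e\,a_d\).

(2) If \(n'<n\), Proposition \ref{prop:major} gives \(h_M(d)=O(d^{n'})\), so the limit is zero. Suppose that \(n'=n\). Choose local coordinates, centred at some point, that consist of functions of polynomial growth. Send each non-zero function to the exponent of the lowest monomial in its Taylor series, for the graded lexicographic order. For \(m\in\mathbb N\), let \(\Gamma_m\subset\mathbb N^n\) be the set of exponents obtained from \(\O_m(M)\).

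Then \(\#\Gamma_m=h_M(m)=O(m^n)\), and \(\Gamma_0=\{0\}\) because \(\lambda_2(M)\geq1\). The semigroup \(\bigcup_m\Gamma_m\times\{m\}\) generates the group \(\mathbb Z^{n+1}\). For such a semigroup the limit of \(\#\Gamma_m/m^n\) exists, by Kaveh--Khovanskii \cite[Corollary 1.16, Theorem 1.18]{KK12}. Since \(h_M\) is monotone, \(h_M(d)/d^n\) has the same limit. Letting \(D\to\infty\) in Theorem \ref{thm:main} shows that it is at most \(1/n!\).

(3) If there are no \(n\) algebraically independent functions, then \(n'\leq n-1\). For an integer \(d\), Proposition \ref{prop:major} gives
\[
h_M(d)\leq\int_0^{d+1}h_M\leq\sum_{j=0}^d\binom{n-1+j}{n-1}=\binom{n+d}{n}.
\]
If \(M=M'\times\C\), then \(M'\) is again a shrinker or has \(\Ric\geq0\). By Cauchy's estimates, each \(u\in\O_d(M)\) is a sum \(\sum_{j=0}^du_jz^j\) with \(u_j\in\O_{d-j}(M')\). Applying Theorem \ref{thm:main} to \(M'\),
\[
h_M(d)\leq\sum_{j=0}^dh_{M'}(j)\leq\int_0^{d+1}h_{M'}\leq\binom{n+d}{n}.\qedhere
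\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
If \(\O_{d_0}(M)\) contained \(n\) algebraically independent functions, then \(h_M(md_0)\geq\binom{n+m}{n}\) for all \(m\). This contradicts Proposition \ref{prop:collapse}. The last assertion follows from Corollary \ref{cor:main}(3).
\end{proof}

\end{document}
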